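\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\def\sX{{\mathsf X}}
\def\sP{{\mathsf P}}
\def\sD{{\mathsf D}}
\def\sQ{{\mathsf Q}}
\def\cP{{\mathcal P}}
\def\cE{{\mathcal E}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\Reals{\mathbb{R}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\def\zero{\mathbf{0}}
\def\one{\mathbf{1}}
\def\ind{\mathbb{I}}
\def\d{{\mathrm d}}
\def\eps{\varepsilon}
\def\ave#1{\langle #1\rangle}
\def\Cov{\operatorname{Cov}}
\def\Lip{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{\bf Coordination in Social Networks at Every Temperature:\\
Rapid Mixing of Plans, Optimal Control,\\ and Ferromagnetic Ground States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n$ agents with binary actions, arbitrary individual preferences, and interaction costs that reward coordination. Each agent has a default behavior in continuous time, and departures from it are charged by relative entropy. Logit (Glauber) revision of actions can take exponentially long to equilibrate in such a network. We prove that logit revision of suitably defined \emph{plans} equilibrates in $O(n\log n)$ steps on every graph of bounded degree, at every temperature, for any fixed accuracy per agent. The argument applies to all submodular costs. It gives a randomized algorithm, polynomial in $n$, the size of the costs and $1/\eps$, that finds the optimal long-run loss of this $2^n$-state control problem to additive error $\eps$. Equivalently, the ground-state energy of the ferromagnetic quantum Ising model with arbitrary local fields can be approximated in classical polynomial time. The ground state can also be sampled after a small random change of the field. When the costs vary arbitrarily in time, we obtain a polynomial-time decentralized strategy whose regret per agent is $O(T^{2/3}\log T)$, independently of $n$. The proof uses invariance under translations of time in place of correlation decay.
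\end{abstract}

\section{Introduction}

\subsection{Myopia vs.\ planning in networks with strong interactions}

Can locally informed agents, at a reasonable computational cost, do nearly as well as a central planner with hindsight? Raginsky and Nedi\'c \cite{RN} posed this question for agents who face unpredictable costs and pay a relative-entropy penalty for leaving their default behavior. Their strategy is the Glauber dynamics, also called logit response or log-linear learning \cite{Blume}. It has small regret when $\Delta\beta<1$, where $\Delta$ is the maximum degree and the inverse temperature $\beta$ weighs cost against effort.

This condition excludes the networks in which collective choice is hardest. Strong incentives to coordinate create several self-sustaining conventions, and myopic agents can stay in an inferior one for a very long time. For the Ising model on general graphs, the Glauber dynamics is fast when $(\Delta-1)\tanh\beta<1$ \cite{MS}, and it can be exponentially slow when $(\Delta-1)\tanh\beta>1$ \cite{GM}.

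There is a computational obstacle as well. In \cite{RN}, effort is measured on the law of the action profile at each single time. For constant costs, the regret is then the sum of the relative entropies between these laws and a Gibbs measure, so an efficient no-regret strategy is an efficient sampler. For coordination costs with arbitrary individual preferences, such a sampler would approximately count independent sets in bipartite graphs (\#BIS) \cite{GJ}. Whether that can be done in polynomial time is a major open problem.

We measure effort on the law of the whole \emph{trajectory}, as is usual in Kullback--Leibler control \cite{Todorov,GRW}. This appears to make the problem harder. Even for known costs, the planner now faces a Markov decision process with $2^n$ states, whose path-integral form is again a ferromagnet with fields of both signs. Our main finding is that this problem is tractable at every temperature, and that logit response solves it once the agents revise plans instead of actions.

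\subsection{An outline of the model and of the results}

Let $V$ be a set of $n$ agents and let $\sX=\{0,1\}^V$. For $W:\sX\to\Reals$ and numbers $\Gamma_v\ge0$, define a symmetric operator on $\Reals^\sX$ by
\begin{align}\label{eq:H}
(H_W\chi)(x)=W(x)\chi(x)-\sum_{v\in V}\Gamma_v\,\chi(x\oplus e_v),
\end{align}
where $x\oplus e_v$ is $x$ with coordinate $v$ flipped. Let $\lambda(W)$ be its least eigenvalue. The optimal long-run loss of the network has this form, and coordination means that $W$ is submodular. In physics, $\lambda(W)$ is the ground-state energy of a ferromagnet in a transverse field.

A \emph{plan} for an agent is a schedule of actions over a window of time. We require every plan to begin with action $0$ and end with action $1$, and we add a small bonus for action $1$ that grows along the window. In one \emph{revision}, a random agent redraws its plan by logit response to the plans of the others. We prove the following.
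\begin{enumerate}
\item Plan revision mixes in $O(\ell^2n\log(n\ell))$ steps for every submodular $W$, where $\ell$ is the length of the window in units set by the local cost scale (Theorem~\ref{thm:mix}). The endpoints and the bonus change the loss rate per agent by $O(1/\ell)$ (Proposition~\ref{prop:value}).
\item The eigenvalue $\lambda(W)$ can be approximated to inverse-polynomial additive error in polynomial time, for every polynomially bounded submodular $W$ given by an oracle. The ground state can be sampled in a smoothed sense (Theorem~\ref{thm:alg} and Corollary~\ref{cor:quantum}).
\item Against arbitrarily varying coordination costs, a strategy based on plan revision has regret $O(nT^{2/3}\log T)$ relative to the best stationary centralized policy, for all $\beta$ and $\Delta$ (Theorem~\ref{thm:regret}).
\end{enumerate}

\subsection{Related literature}

The reduction of Kullback--Leibler control to a principal eigenvalue is due to Donsker and Varadhan \cite{DV} and Todorov \cite{Todorov}. Online versions were studied by Guan, Raginsky and Willett \cite{GRW} and by Neu and G\'omez \cite{NG}. Their strategies solve eigenproblems on the full state space, which here has exponential size. When all $\Gamma_v$ vanish, computing $\lambda(W)$ is submodular minimization, which is tractable both offline \cite{GLS} and online \cite{HK}.

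The closest algorithmic result is due to Bravyi \cite{Bravyi}, who treated the ferromagnetic transverse-field Ising model by reduction to the algorithm of Jerrum and Sinclair \cite{JS}. Bravyi and Gosset \cite{BG} treated a further family of quantum ferromagnets. These methods do not allow longitudinal fields of both signs, that is, agents who prefer different actions. With such fields the partition function is \#BIS-hard to approximate \cite{GJ}, and the recent algorithm of Liu and Yin \cite{LY} for \#BIS takes time $\exp(\widetilde O(N^{1/3}))$ on $N$ vertices. With couplings of both signs, the ground-energy problem is StoqMA-complete \cite{BH}. To our knowledge, no polynomial-time algorithm was known for the ground energy with ferromagnetic couplings and arbitrary fields.

Our distribution on plans is a Suzuki--Trotter path integral \cite{Suzuki}. Plan revision is the heat-bath update of Krzakala, Rosso, Semerjian and Zamponi \cite{KRSZ}. Its mixing has been analyzed on trees \cite{MW} and at high temperature \cite{CS}. What we add is the choice of endpoints and bonus, and the proof that this choice removes all bottlenecks.

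Several older ideas lie behind that proof. Comparing a solution with its own translates is the sliding method of Berestycki and Nirenberg \cite{BN}. Using a boundary to seed a better phase is the principle of spatial coupling \cite{KRU}. We carry out the translation along canonical paths, in the manner of \cite{JS}, and we use increasing densities as in Peres and Winkler \cite{PW}. In game theory, forward-looking populations are known to be able to escape inferior equilibria \cite{MM,HS}. Finally, our online strategy is a form of following the perturbed leader \cite{Hannan,KV}.

\subsection{Notation and preliminaries}

The letter $C$ denotes a positive absolute constant that may change from line to line. We write $\ave{\nu,g}=\sum_x\nu(x)g(x)$, and $D(\cdot\|\cdot)$ is relative entropy. For $x\in\sX$, let $|x|=\sum_vx_v$. The constant profiles are $\zero$ and $\one$.

Let $\partial_vW(x)$ be the value of $W$ with $x_v$ set to $1$ minus its value with $x_v$ set to $0$, and let $\Lip(W)=\max_{v,x}|\partial_vW(x)|$. The function $W$ is \emph{submodular} if $\partial_u\partial_vW\le0$ for all $u\ne v$. We call $(W,\Gamma)$ \emph{$B$-bounded} if, for all $u$ and $x$,
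\begin{align}\label{eq:bounded}
\Lip(W)\le B,\qquad \sum_{v\ne u}|\partial_u\partial_vW(x)|\le B,\qquad \Gamma_u\le B.
\end{align}
This always holds with $B=\max\{4n\|W\|_\infty,\max_v\Gamma_v\}$.

Cubes are ordered coordinatewise, and ``increasing'' means nondecreasing. We write $\mu\preceq\nu$ if $\ave{\mu,g}\le\ave{\nu,g}$ for every increasing $g$. A strictly positive probability measure $\pi$ on a cube is \emph{attractive} if $-\ln\pi$ is submodular.

\begin{lemma}[Fortuin, Kasteleyn and Ginibre \cite{FKG}]\label{lm:FKG}
If $\pi$ is attractive, then $\Cov_\pi(g,h)\ge0$ for all increasing $g,h$.
\end{lemma}

We use two immediate consequences. If $\nu$ has an increasing (respectively, decreasing) density with respect to an attractive $\pi$, then $\nu\succeq\pi$ (respectively, $\nu\preceq\pi$). Also, if some coordinates are fixed, the conditional law of the others is attractive and is stochastically increasing in the fixed values.

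\section{The model and problem formulation}

The agents are the vertices of a graph $G=(V,E)$ of maximum degree $\Delta$. Time is continuous, and the action profile $X_s\in\sX$ starts at $\zero$. By default the agents act independently, and agent $v$ leaves action $i$ at rate $a_v(i)\in[\theta,1]$, where $\theta>0$. An example is an agent that redraws its action from a fixed, fully mixed strategy at rate one. Let $\sP_0$ be the law of the default trajectory on $[0,T]$.

The cost per unit time at time $s$ is
\begin{align*}
f_s(x)=\sum_{v\in V}\phi_{v,s}(x_v)+\sum_{\{u,v\}\in E}\psi_{u,v,s}(x_u,x_v).
\end{align*}
All local terms take values in $[-1,1]$. The individual terms are otherwise arbitrary. Each interaction term satisfies the \emph{coordination condition}
\begin{align}\label{eq:coord}
\psi(0,0)+\psi(1,1)\le\psi(0,1)+\psi(1,0).
\end{align}
The map $s\mapsto f_s$ is piecewise constant and fixed in advance. At time $s$, an agent knows only its own earlier costs and those of its edges. A strategy whose trajectory has law $\sP$ incurs the loss
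\begin{align*}
\mathcal L_T(\sP)=\beta\,\E_\sP\int_0^Tf_s(X_s)\,\d s+D(\sP\|\sP_0).
\end{align*}

A \emph{stationary policy} consists of switching rates $b_v(x)\ge0$, which may depend on the entire profile, and an invariant law $\nu$ for these rates. Its loss per unit time under a cost $f$ is
\begin{align}\label{eq:rate}
\beta\ave{\nu,f}+\sum_x\nu(x)\sum_v\Big[b_v(x)\ln\frac{b_v(x)}{a_v(x_v)}-b_v(x)+a_v(x_v)\Big].
\end{align}
The second term is the relative entropy rate with respect to the default. Put
\begin{align}\label{eq:Wf}
W_f(x)=\beta f(x)+\sum_va_v(x_v),\qquad \Gamma_v=\sqrt{a_v(0)a_v(1)}.
\end{align}

\begin{lemma}[\cite{DV,Todorov}]\label{lm:eig}
The minimum of \eqref{eq:rate} over all stationary policies is $\lambda(W_f)$.
\end{lemma}

A short proof is in Appendix~\ref{app:eig}. Let $F_t=t^{-1}\int_0^tf_s\,\d s$. Since \eqref{eq:rate} is affine in $f$, the regret against the best stationary policy in hindsight is
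\begin{align*}
R_T=\mathcal L_T(\sP)-T\lambda(W_{F_T}).
\end{align*}
We seek to compute $\lambda$, and to make $R_T$ sublinear in $T$, with polynomial computation and no restriction on $\beta$.

\section{The main results}

Fix $B>0$, numbers $\Gamma_v\in(0,B]$ and an integer $\ell\ge4$. Set
\begin{align*}
m=n\ell,\qquad K=m\ell,\qquad \delta=\frac1{mB},\qquad p_v=\delta\Gamma_v\le\frac1m.
\end{align*}
The planning window has $K$ slots of length $\delta$, so its length is $K\delta=\ell/B$. A \emph{plan profile} is a sequence $\bx=(x^1,\ldots,x^K)\in\sX^K$, with the fixed endpoints
\begin{align*}
x^0=\zero,\qquad x^{K+1}=\one.
\end{align*}
The plan of agent $v$ is $(x_v^1,\ldots,x_v^K)$. Let $N_v(\bx)$ be the number of $k\in\{0,\ldots,K\}$ with $x_v^k\ne x_v^{k+1}$. For $W:\sX\to\Reals$, define
\begin{align}\label{eq:pi}
\pi_W(\bx)=\frac1{Z(W)}\prod_vp_v^{N_v(\bx)}\cdot
\exp\Big(-\delta\sum_{k=1}^KW(x^k)+\frac1{K^2}\sum_{k=1}^Kk|x^k|\Big),
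\end{align}
where $Z(W)$ is the normalizing constant. The last term in the exponent is the \emph{bonus}, and it lies in $[0,n]$. If $W$ is submodular, then $\pi_W$ is attractive, because $p_v\le1$.

Let $\pi_W^k$ be the law of $x^k$ under $\pi_W$, and put
\begin{align*}
\nu_W=\frac1K\sum_{k=1}^K\pi_W^k,\qquad \Lambda(W)=-\frac{\ln Z(W)}{K\delta}.
\end{align*}
The function $\Lambda$ is concave, and its derivative at $W$ in the direction $h$ is $\ave{\nu_W,h}$. We first record that it approximates $\lambda$.

\begin{proposition}\label{prop:value}
For every $W$ with $\Lip(W)\le B$, submodular or not,
\begin{align*}
|\Lambda(W)-\lambda(W)|\le\frac B\ell\Big(15n+2\sum_v\ln\frac B{\Gamma_v}\Big).
\end{align*}
\end{proposition}

In a \emph{revision}, a uniformly chosen agent $v$ redraws its whole plan from $\pi_W$, conditionally on the other plans. The conditional law is a two-state Markov chain along the slots. It can be sampled by dynamic programming, with $O(K)$ arithmetic operations and evaluations of $\partial_vW$. In the network model, these involve only the costs of $v$ and the plans of its neighbors. Let $\cP$ be the transition kernel of one revision.

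\begin{theorem}\label{thm:mix}
If $W$ is submodular and $(W,\Gamma)$ is $B$-bounded, then for every plan profile $\bx$ and every integer $t\ge0$,
\begin{align*}
\|\cP^t(\bx,\cdot)-\pi_W\|_{\rm TV}\le3n^3\ell^2\exp\Big(-\frac t{C\ell^2n}\Big).
\end{align*}
\end{theorem}

\noindent We make three comments on this result.
\begin{enumerate}
\item The rate $1/(C\ell^2n)$ plays the role of the curvature $(1-\Delta\beta)/n$ in \cite{RN}. We assume no correlation decay, no uniqueness of phases, and no spectral gap for $H_W$.
\item The fixed endpoints matter. With free endpoints and $\Gamma\to0$, plans become constant. Revision then reduces to ordinary Glauber dynamics, at a temperature that falls as $\ell$ grows.
\item With our endpoints and $\Gamma\to0$, each plan switches exactly once. The total cost is then essentially the Lov\'asz extension \cite{Lovasz} of $W$, a convex function of the switching times. The theorem shows that tractability persists when agents switch back and forth.
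\end{enumerate}

\begin{theorem}\label{thm:alg}
Let $W$ be a submodular function given by an evaluation oracle, let $\Gamma_v\ge0$, and let $(W,\Gamma)$ be $B$-bounded. Let $0<\eps\le1/2$.
\begin{enumerate}
\item A randomized algorithm finds $\lambda(W)$ to within $\eps nB$, with probability at least $3/4$, using $n^2\eps^{-6}\operatorname{polylog}(n/\eps)$ evaluations and arithmetic operations.
\item Suppose all $\Gamma_v>0$, and let $0<u_0\le B$. Let $\chi_u$ be the positive unit ground state of $H_{W-u|\cdot|}$. Given $u\in[0,u_0]$, a randomized algorithm running in time polynomial in $n$, $B/u_0$ and $1/\eps$ outputs a profile whose law $\hat\nu_u$ satisfies
\begin{align*}
\frac1{u_0}\int_0^{u_0}\|\hat\nu_u-\chi_u^2\|_{\rm TV}\,\d u\le\eps.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:quantum}
Let $H=-\sum_{u<v}J_{uv}\sigma_u^z\sigma_v^z+\sum_vA_v$ act on $n$ qubits, where $J_{uv}\ge0$ and $A_v$ is any Hermitian operator on qubit $v$. A classical randomized algorithm finds the least eigenvalue of $H$ to additive error $\eps$, with probability at least $3/4$, in time polynomial in $n$, $1/\eps$, $\max J_{uv}$ and $\max\|A_v\|$.
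\end{corollary}

\begin{proof}
Conjugation by diagonal one-qubit unitaries makes the off-diagonal entries of each $A_v$ real and nonpositive. The result has the form \eqref{eq:H} with $\partial_u\partial_vW=-4J_{uv}\le0$. Apply Theorem~\ref{thm:alg} with accuracy $\min\{1/2,\eps/(nB)\}$.
\end{proof}

Flipping the spins on one side extends the corollary to antiferromagnets on bipartite graphs. Submodularity cannot simply be dropped. Indeed, $\beta\min f\le\lambda(W_f)\le\beta\min f+n$ by Lemma~\ref{lm:eig}, so without \eqref{eq:coord} the problem contains \textsc{Max-Cut}.

We now return to unknown costs. The strategy is given in Figure~\ref{fig:strategy}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}\small
\textsf{Parameters:} $B=4\beta(\Delta+1)+2$; $\ell=\lceil(BT)^{1/3}\rceil$; $\Gamma$ as in \eqref{eq:Wf}; period length $L=(K+1)\delta+1/B$; tolerance $\zeta=\theta/(BK^2)$.

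\medskip
\textsf{Initialization:} draw two independent public numbers, $U$ uniform on $[0,B/\ell]$ and $\tau$ uniform on $(0,L]$. All agents play $0$ until time $\tau$.

\medskip
At each time $t=\tau,\tau+L,\tau+2L,\ldots$ before $T$:
\begin{itemize}
\item[(1)] Let $W^t=W_{F_t}-U|\cdot|$. With fresh randomness, perform enough revisions for the bound of Theorem~\ref{thm:mix} to be at most $\zeta$. Call the result $\bx$.
\item[(2)] For $k=0,\ldots,K$, each agent with $x_v^k\ne x_v^{k+1}$ switches at an independent uniform time in the slot $[t+k\delta,t+(k+1)\delta)$.
\item[(3)] In the last $1/B$ units of the period, each agent returns to $0$ at an independent uniform time.
\end{itemize}
\end{minipage}}
\caption{Online optimization by plan revision.}
\label{fig:strategy}
\end{figure}

\begin{theorem}\label{thm:regret}
For every graph, every $\beta>0$, every $T\ge32$ and all costs satisfying \eqref{eq:coord}, the strategy of Figure~\ref{fig:strategy} has
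\begin{align*}
R_T\le C\,n\,(BT)^{2/3}\ln\frac{BT}\theta .
\end{align*}
On average, each agent revises its plan $O\big((BT)^{2/3}\ln(nBT/\theta)\big)$ times per period.
\end{theorem}

\noindent This should be compared with \cite{RN} as follows.
\begin{enumerate}
\item There is no condition on $\Delta\beta$. The regret per agent does not depend on $n$, and the number of revisions per agent is logarithmic in $n$.
\item The setting is different. We charge effort on trajectories, and we treat binary coordination costs. Our agents control their switching times, share two random numbers, and exchange tentative plans with their neighbors. This exchange is taken to consume no model time. Our dependence on $T$ is polynomial, whereas theirs is polylogarithmic.
\end{enumerate}

\section{Proofs}

Adding a constant to $W$ leaves $\pi_W$ unchanged and shifts $\Lambda$ and $\lambda$ equally. In Sections~\ref{ssec:value}--\ref{ssec:alg} we therefore assume $W(\zero)=0$. If $\Lip(W)\le B$, this gives $\delta\|W\|_\infty\le n/m=1/\ell$.

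\subsection{Proof of Proposition~\ref{prop:value}}\label{ssec:value}

Let $\sD$ be the diagonal matrix with entries $e^{-\delta W(x)}$, and let
\[
\sQ=\bigotimes_v\begin{pmatrix}1&p_v\\p_v&1\end{pmatrix}.
\]
Both matrices are positive definite. Let $\rho$ be the largest eigenvalue of $\sD^{1/2}\sQ\sD^{1/2}$, which has the same spectrum as $\sD\sQ$ and $\sQ^{1/2}\sD\sQ^{1/2}$. Its diagonal entry at $\zero$ is $1$, so $1\le\rho\le\|\sD\|\|\sQ\|\le e^{2/\ell}$. Without the bonus, the normalizing constant in \eqref{eq:pi} would be $Z_0=[\sQ(\sD\sQ)^K]_{\zero,\one}$, and $Z_0\le Z(W)\le e^nZ_0$.

\paragraph{The endpoints.} The columns of $\sQ^{1/2}$ are unit vectors, so $Z_0\le\rho^K$. For a lower bound, write
\[
\sQ(\sD\sQ)^K=(\sQ\sD)^m\cdot\sQ(\sD\sQ)^{K-2m}\cdot(\sD\sQ)^m.
\]
Each outer factor dominates $e^{-n}\sQ^m$ entrywise. Every entry of $\sQ^m$ is at least $\prod_vmp_v=\prod_v\Gamma_v/B$. Since $\sQ$ dominates the identity entrywise, the entries of the middle factor sum to at least $\operatorname{tr}(\sD\sQ)^{K-2m}\ge\rho^{K-2m}\ge e^{-4n}\rho^K$. Hence
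\begin{align}\label{eq:ends}
|\ln Z(W)-K\ln\rho|\le7n+2\sum_v\ln(B/\Gamma_v).
\end{align}

\paragraph{The discretization.} Expand $\sD^{1/2}\sQ\sD^{1/2}$ and $e^{-\delta H_W}$ in powers of $\delta$. Each equals $I-\delta H_W$ plus a remainder of norm at most $e^{2/\ell}-1-2/\ell\le4/\ell^2$. Thus $|\rho-e^{-\delta\lambda(W)}|\le8/\ell^2$. Both numbers are at least $1$, since $\lambda(W)\le W(\zero)=0$. It follows that $|K\ln\rho+K\delta\lambda(W)|\le8K/\ell^2=8n$. Add this to \eqref{eq:ends} and divide by $K\delta=\ell/B$. \qed

\subsection{Proof of Theorem~\ref{thm:mix}}

The idea is to move all plans one slot earlier. Because of the endpoints and the bonus, this raises the plan profile in the stochastic order by a definite amount. Yet the move meets no barrier, since it can be made by displacing one switch at a time through profiles of nearly equal probability. Consequently, an increasing function that is correlated with the total number of ones must be sensitive to the displacement of single switches. A revision by one agent detects such sensitivity.

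Section~\ref{ssec:one} proves the last assertion, Section~\ref{ssec:slide} carries out the translation, and Section~\ref{ssec:finish} combines the two. Write $\pi=\pi_W$ and
\begin{align*}
M(\bx)=\sum_{k=1}^K|x^k|,\qquad Y(\bx)=|x^1|+|x^K|,\qquad \Psi=Y+\frac M{m^2}.
\end{align*}
Let $\E_v$ and $\Cov_v$ be expectation and covariance given all plans except that of $v$, and put
\[
\cE(g,h)=\sum_v\E_\pi\Cov_v(g,h).
\]
Let $\partial_{v,k}$ be the difference operator in the coordinate $x_v^k$. The sensitivity of an increasing $g$ to the displacement of upward switches is
\begin{align*}
\Phi(g)=\sum_v\sum_{k=1}^K\E_\pi\Big[\ind\big\{(x_v^{k-1},x_v^k,x_v^{k+1})=(0,0,1)\big\}\,\partial_{v,k}g\Big].
\end{align*}

\subsubsection{The plan of a single agent}\label{ssec:one}

Fix $v$ and the other plans. Write $\xi_k=x_v^k$ and $p=p_v$, so that $\xi_0=0$ and $\xi_{K+1}=1$. In this subsection, probabilities refer to the conditional law of $\xi$, which is proportional to
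\begin{align}\label{eq:line}
p^{N_v}\exp\Big(\sum_{k=1}^Kh_k\xi_k\Big),\qquad 0<p\le\frac1m,\quad |h_k|\le\frac2m .
\end{align}
Here $h_k=-\delta\,\partial_vW(x^k)+k/K^2$. For $1\le k\le K+1$, let $I_k^{ij}=\ind\{\xi_{k-1}=i,\xi_k=j\}$ and $P_k^{ij}=\E I_k^{ij}$.

\begin{lemma}\label{lm:hazard}
For any law of the form \eqref{eq:line},
\begin{align*}
P_k^{01}\le\frac{e^3}mP_k^{11}\quad\text{if }k\ge m+1,\qquad
P_k^{01}\le\frac{e^3}mP_k^{00}\quad\text{if }k\le K+1-m.
\end{align*}
In particular, $\Prob(\xi_1=1)$ and $\Prob(\xi_K=0)$ are at most $e^3/m$, $\Prob(\xi_1=0)\ge(1+e^3/m)^{-1}$, and $\E N_v\le C\ell$.
\end{lemma}

\begin{proof}
Let $\alpha_j(i)$ be the total weight of the initial segments $(\xi_0,\ldots,\xi_j)$ with $\xi_j=i$, and let $r_j=\alpha_j(1)/(p\,\alpha_j(0))$. Then $P_k^{11}=r_{k-1}P_k^{01}$, and
\[
r_0=0,\qquad r_j=e^{h_j}\frac{1+r_{j-1}}{1+p^2r_{j-1}}.
\]
The right-hand side is increasing in $r_{j-1}$. For $0\le r\le m$, its value at $r$ is at least $e^{-3/m}(1+r)$. Starting from $r_j\ge0$, induction gives $r_{j+i}\ge ie^{-3i/m}$ for $0\le i\le m$. Hence $r_j\ge e^{-3}m$ for $j\ge m$, which is the first inequality.

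The map $\xi_k\mapsto1-\xi_{K+1-k}$ preserves the class \eqref{eq:line} and turns the first inequality into the second. The endpoint bounds are the cases $k=1$ and $k=K+1$. Finally, at least one of the two inequalities applies to each $k$, and $N_v\le2\sum_kI_k^{01}$.
\end{proof}

\begin{lemma}\label{lm:flux}
For every increasing $g:\sX^K\to\Reals$, we have $\Phi(g)\le C\,\cE(g,\Psi)$.
\end{lemma}

\begin{proof}
With $v$ and the other plans fixed, put
\[
d_k=\Cov(g,\xi_k),\qquad c_k^{ij}=\Cov(g,I_k^{ij}),\qquad
S_k=\E\big[p^{2(1-\xi_{k+1})}(1-\xi_k)\,\partial_{v,k}g\big].
\]
Then $d_k\ge0$ and $d_0=d_{K+1}=0$. The coefficient of $\partial_{v,k}g$ in $S_k$ is nonnegative, and it equals $1$ on the pattern $(0,0,1)$. So it suffices to prove
\begin{align}\label{eq:goal}
\sum_{k=1}^KS_k\le C\Big(d_1+d_K+\frac1{m^2}\sum_{k=1}^Kd_k\Big)=C\Cov_v(g,\Psi),
\end{align}
and then to average over the other plans and sum over $v$.

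We first bound the $c_k^{ij}$. By Lemma~\ref{lm:FKG} and the identity $I_k^{11}-I_k^{00}=\xi_{k-1}+\xi_k-1$,
\begin{align}\label{eq:c11}
c_k^{11}\ge0\ge c_k^{00},\qquad c_k^{11}-c_k^{00}=d_{k-1}+d_k .
\end{align}
For $2\le k\le K$, the ratio $c_k^{ij}/P_k^{ij}=\E[g\mid\xi_{k-1}=i,\xi_k=j]-\E g$ is increasing in $(i,j)$. Thus $c_k^{01}/P_k^{01}$ lies between $c_k^{00}/P_k^{00}$ and $c_k^{11}/P_k^{11}$. Lemma~\ref{lm:hazard} and \eqref{eq:c11} now give
\begin{align}\label{eq:c01}
|c_k^{01}|\le\frac{e^3}m(d_{k-1}+d_k),\qquad m+1\le k\le K+1-m.
\end{align}

Next we express $S_k$ through these covariances. Changing $\xi_k$ from $1$ to $0$ multiplies the weight \eqref{eq:line} by $e^{-h_k}p^{2(\xi_{k-1}+\xi_{k+1}-1)}$. Therefore
\[
S_k=\E\Big[g\cdot\Big(e^{-h_k}p^{2\xi_{k-1}}\xi_k-p^{2(1-\xi_{k+1})}(1-\xi_k)\Big)\Big].
\]
Taking $g=1$ shows that the factor multiplying $g$ has mean zero. Hence
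\[
S_k=e^{-h_k}\big(c_k^{01}+p^2c_k^{11}\big)-\big(c_{k+1}^{01}+p^2c_{k+1}^{00}\big).
\]

We sum these identities with weights that cancel the terms not covered by \eqref{eq:c01}. Set $\omega_k=1$ for $m\le k\le K+1-m$. Define the remaining weights by $\omega_ke^{-h_k}=\omega_{k-1}$, for $2\le k\le m$ and for $K+2-m\le k\le K$. Then $e^{-2}\le\omega_k\le e^2$. Since $c_1^{01}=d_1$ and $c_{K+1}^{01}=-d_K$,
\begin{align*}
\sum_{k=1}^K\omega_kS_k
=\omega_1e^{-h_1}d_1+\omega_Kd_K
+\sum_{k=m+1}^{K+1-m}(e^{-h_k}-1)c_k^{01}
+p^2\sum_{k=1}^K\omega_k\big(e^{-h_k}c_k^{11}-c_{k+1}^{00}\big).
\end{align*}
We have $|e^{-h_k}-1|\le4/m$ and $p^2\le1/m^2$. By \eqref{eq:c11} and \eqref{eq:c01}, each of the two sums on the right is at most $Cm^{-2}\sum_kd_k$. As $S_k\ge0$, this proves \eqref{eq:goal}.
\end{proof}

\subsubsection{Sliding all plans by one slot}\label{ssec:slide}

\begin{lemma}\label{lm:slide}
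For every increasing $g:\sX^K\to\Reals$, we have $\Cov_\pi(g,M)\le CK^2\Phi(g)$.
\end{lemma}

\begin{proof}
Put $\kappa=K^{-2}$. For $\by=(y^1,\ldots,y^{K-1})\in\sX^{K-1}$, let $y^0=\zero$, $y^K=\one$, and
\[
\by^-=(\zero,y^1,\ldots,y^{K-1}),\qquad \by^+=(y^1,\ldots,y^{K-1},\one).
\]
Draw $\by$ from the law $q(\by)=\pi(\by^-)/\pi(x^1=\zero)$. We bound $\E_q[g(\by^+)-g(\by^-)]$ from both sides.

\paragraph{The lower bound.} The law of $\by^-$ is $\pi(\cdot\mid x^1=\zero)$, which is $\preceq\pi$. The profiles $\by^-$ and $\by^+$ have the same numbers of switches, and each $y^j$ sits one slot later in $\by^-$. So \eqref{eq:pi} shows that $\pi(\by^-)$ is a constant multiple of $\pi(\by^+)e^{\kappa M(\by^+)}$.

Let $\tilde\pi\propto e^{\kappa M}\pi$, which is attractive. The law of $\by^+$ is then $\tilde\pi(\cdot\mid x^K=\one)$, which is $\succeq\tilde\pi$. Consequently,
\begin{align}\label{eq:lower}
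\E_q[g(\by^+)-g(\by^-)]\ge\ave{\tilde\pi,g}-\ave{\pi,g}
=\frac{\Cov_\pi(g,e^{\kappa M})}{\ave{\pi,e^{\kappa M}}}
\ge\frac\kappa e\Cov_\pi(g,M).
\end{align}
In the last step we used $0\le\kappa M\le1$ and applied Lemma~\ref{lm:FKG} to the increasing function $e^{\kappa M}-\kappa M$.

\paragraph{The upper bound.} Join $\by^-$ to $\by^+$ by a path in $K$ stages. During stage $k$ the profile is
\[
\bx=(y^1,\ldots,y^{k-1},z,y^k,\ldots,y^{K-1}).
\]
The entry $z$ in slot $k$ moves from $y^{k-1}$ to $y^k$ by flipping, in a fixed order, the coordinates in which they differ. Stage $1$ starts at $\by^-$, each stage ends where the next begins, and stage $K$ ends at $\by^+$.

Since $z_v\in\{y_v^{k-1},y_v^k\}$, the numbers $N_v$ are constant along the path. Every profile $\bx$ on it therefore satisfies
\[
\frac{\pi(\by^-)}{\pi(\bx)}
=\exp\Big(\delta W(z)-\kappa k|z|+\kappa\sum_{j<k}|y^j|\Big)
\le\exp\Big(\frac1\ell+\frac nK\Big)\le e.
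\]
By Lemmas~\ref{lm:FKG} and~\ref{lm:hazard},
\[
\pi(x^1=\zero)\ge\prod_v\pi(x_v^1=0)\ge(1+e^3/m)^{-n}\ge1/C.
\]
Hence $q(\by)\le C\pi(\bx)$ along the whole path.

A flip from $1$ to $0$ cannot increase $g$. A flip of $x_v^k$ from $0$ to $1$ starts at a profile $\bx$ with $(x_v^{k-1},x_v^k,x_v^{k+1})=(0,0,1)$, and it increases $g$ by $\partial_{v,k}g(\bx)$. A given triple $(\bx,v,k)$ is used at most once, and by at most one $\by$, because $\by$ is obtained from $\bx$ by deleting slot $k$. Summing over the paths gives
\[
\E_q[g(\by^+)-g(\by^-)]\le C\Phi(g).
\]
Together with \eqref{eq:lower}, this proves the lemma.
\end{proof}

\subsubsection{Completing the proof}\label{ssec:finish}

Let $g$ be increasing. Since $K/m=\ell$, Lemmas~\ref{lm:flux} and~\ref{lm:slide} give
\begin{align}\label{eq:bulk}
m^{-2}\Cov_\pi(g,M)\le C\ell^2\,\cE(g,\Psi).
\end{align}
It remains to treat $Y$. By the law of total covariance,
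\[
\Cov_\pi(g,Y)=\cE(g,Y)+\Cov_\pi(g,\bar Y),\qquad \bar Y=\sum_v\E_v[x_v^1+x_v^K].
\]
Raise one coordinate $x_u^k$ from $0$ to $1$. The term $v=u$ of $\bar Y$ is unchanged. For $v\ne u$, only the field $h_k$ in \eqref{eq:line} changes. By \eqref{eq:bounded}, the absolute values of these changes sum over $v$ to at most $\delta B=1/m$. Throughout th class \eqref{eq:line}, Lemma~\ref{lm:hazard} gives
\[
\Big|\frac{\partial}{\partial h_k}\E[\xi_1+\xi_K]\Big|
=|\Cov(\xi_1+\xi_K,\xi_k)|\le\Prob(\xi_1=1)+\Prob(\xi_K=0)\le\frac{2e^3}m.
\]
So $2e^3m^{-2}M-\bar Y$ is increasing, and $\Cov_\pi(g,\bar Y)\le2e^3m^{-2}\Cov_\pi(g,M)$. Also $\cE(g,Y)\le\cE(g,\Psi)$, because $\cE(g,M)\ge0$. Combining these facts with \eqref{eq:bulk}, we obtain
\begin{align}\label{eq:key}
\Cov_\pi(g,\Psi)\le C\ell^2\,\cE(g,\Psi)\qquad\text{for every increasing }g.
\end{align}

The kernel $\cP=\frac1n\sum_v\E_v$ is self-adjoint in $L^2(\pi)$. Its trajectories from all initial states admit an order-preserving coupling: choose the same agent, and draw its slots in order using common uniform variables. Thus $\cP$ maps increasing functions to increasing functions. Moreover,
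\[
\Cov_\pi(\cP g,\Psi)=\Cov_\pi(g,\Psi)-\frac1n\cE(g,\Psi).
\]
Iterating \eqref{eq:key} therefore yields
\[
\Cov_\pi(\cP^tg,\Psi)\le e^{-t/(C\ell^2n)}\Cov_\pi(g,\Psi).
\]

Let $\top$ and $\bot$ be the largest and smallest plan profiles. Apply the last bound to the increasing function $g=\ind_\top/\pi(\top)-\ind_\bot/\pi(\bot)$, which has mean zero. By self-adjointness,
\[
\cP^t\Psi(\top)-\cP^t\Psi(\bot)\le e^{-t/(C\ell^2n)}\big(\Psi(\top)-\Psi(\bot)\big)=(2n+1)e^{-t/(C\ell^2n)}.
\]
If the coupled trajectories from $\top$ and $\bot$ differ, their values of $\Psi$ differ by at least $m^{-2}$. If they agree, then all trajectories agree, including one started from $\pi$. The total variation distance is therefore at most $3nm^2e^{-t/(C\ell^2n)}$, as claimed. \qed

\subsection{Proof of Theorem~\ref{thm:alg}}\label{ssec:alg}

We need a stability estimate, which will also be used for the regret. For $\eta>0$, put
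\[
\Theta_k(W,\eta)=\big\langle\pi^k_{W-\eta|\cdot|}-\pi^k_{W+\eta|\cdot|},\,|\cdot|\big\rangle .
\]

\begin{lemma}\label{lm:stable}
Let $W$ be submodular, and let $h,h':\sX\to\Reals$ be arbitrary functions with $\Lip(h)\le\eta$. Then, for each $k$,
\begin{align*}
|\ave{\pi^k_{W+h}-\pi^k_W,h'}|\le2\Lip(h')\,\Theta_k(W,\eta),
\qquad \int_\Reals\Theta_k(W-u|\cdot|,\eta)\,\d u\le2n\eta.
\end{align*}
\end{lemma}

\begin{proof}
The measures $\pi_-=\pi_{W+\eta|\cdot|}$ and $\pi_+=\pi_{W-\eta|\cdot|}$ are attractive. Since $\eta|\cdot|\pm h$ are increasing, $\pi_{W+h}$ has an increasing density with respect to $\pi_-$ and a decreasing density with respect to $\pi_+$. Hence $\pi_-\preceq\pi_{W+h}\preceq\pi_+$. The functions $\Lip(h')|\cdot|\pm h'$ are also increasing, so
\[
|\ave{\pi^k_{W+h}-\pi_-^k,h'}|\le\Lip(h')\ave{\pi^k_{W+h}-\pi_-^k,|\cdot|}\le\Lip(h')\,\Theta_k(W,\eta).
\]
The same holds with $h=0$, which proves the first claim. The second holds because $u\mapsto\ave{\pi^k_{W-u|\cdot|},|\cdot|}$ is increasing with values in $[0,n]$.
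\end{proof}

\paragraph{Part 1.} Replace each $\Gamma_v$ by $\max\{\Gamma_v,\eps B/4\}$. This changes $H_W$, and hence $\lambda(W)$, by at most $\eps nB/4$. Choose $\ell=\lceil4\eps^{-1}(15+2\ln(4/\eps))\rceil$. By Proposition~\ref{prop:value}, passing from $\lambda(W)$ to $\Lambda(W)$ costs at most another $\eps nB/4$. Now
\[
\Lambda(W)=\Lambda(0)+\int_0^1\ave{\nu_{sW},W}\,\d s.
\]
Under $\pi_0$ the agents are independent, so $\Lambda(0)$ can be computed in $O(nK)$ operations.

To estimate the integral, draw $s$ uniformly from $[0,1]$, sample $\bx$ from $\pi_{sW}$ to total variation error $\eps/8$, and record $K^{-1}\sum_kW(x^k)$. This number lies in $[-nB,nB]$, so its bias is at most $\eps nB/4$. By Chebyshev's inequality, the average of $\lceil64/\eps^2\rceil$ independent records is within $\eps nB/4$ of its mean with probability at least $3/4$.

Theorem~\ref{thm:mix} applies to $sW$. Each sample thus takes $O(n\ell^2\ln(n\ell))$ revisions, and each revision takes $O(n\ell^2)$ operations. This gives the stated cost.

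\paragraph{Part 2.} Put $\eta=\eps u_0/(16n)$, $\eps'=\eps\eta/8$ and $W_u=W-u|\cdot|$. Construct the plan measures with $3B$ in place of $B$, and with $\max\{\Gamma_v,\eps'/(2n)\}$ in place of $\Gamma_v$. By Proposition~\ref{prop:value}, some $\ell$ polynomial in $n$, $B/u_0$ and $1/\eps$ ensures that
\[
|\Lambda(W')-\lambda(W')|\le\eps'\qquad\text{whenever }\Lip(W')\le3B.
\]
Here $\lambda$ refers to the original $\Gamma$.

Let $h$ be the indicator of any subset of $\sX$, so that $\Lip(h)\le1$. Using $\chi_u$ as a trial vector for $H_{W_u+\eta h}$, and then the concavity of $\Lambda$, we get
\begin{align*}
\eta\ave{\chi_u^2,h}&\ge\lambda(W_u+\eta h)-\lambda(W_u)\\
&\ge\Lambda(W_u+\eta h)-\Lambda(W_u)-2\eps'
\ge\eta\ave{\nu_{W_u+\eta h},h}-2\eps'.
\end{align*}
Apply Lemma~\ref{lm:stable} and maximize over $h$ to obtain
\[
\|\nu_{W_u}-\chi_u^2\|_{\rm TV}\le\frac{2\eps'}\eta+\frac2K\sum_k\Theta_k(W_u,\eta).
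\]
The average of the right-hand side over $u\in[0,u_0]$ is at most $\eps/4+4n\eta/u_0=\eps/2$. The algorithm samples from $\pi_{W_u}$ to error $\eps/2$, using Theorem~\ref{thm:mix}, and outputs the profile in a uniformly chosen slot. \qed

\medskip
In both parts, rounding the numbers involved to polynomially many bits has a negligible effect, so the bit complexity is polynomial as well.

\subsection{Proof of Theorem~\ref{thm:regret}}

We bound the loss in one period in terms of $\Lambda$. Averaging over $\tau$ and $U$ then turns the sum over periods into the integral of a derivative.

Subtracting $f_s(\zero)$ from $f_s$ changes neither the strategy nor the regret, so assume $f_s(\zero)=0$. Put $f_s=0$ for $s>T$, let $A=\ln(eB/\theta)$, and define $W^s=W_{F_s}-U|\cdot|$ for all $s>0$. Every admissible cost $f$ has
\[
\Lip(f)\le2(\Delta+1),\qquad \sum_{v\ne u}|\partial_u\partial_vf|\le4\Delta.
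\]
Hence $\Lip(\beta f)\le B/2$, and $W^s$ is submodular with $(W^s,\Gamma)$ $B$-bounded. Also $\|W^s\|_\infty\le2nB$, so $|\Lambda(W^s)|\le CnBA$ by Proposition~\ref{prop:value}. Since $BT\ge64$, we have $\ell\ge4$ and
\[
\ell/B=K\delta\le L\le(\ell+2)/B\le T.
\]

Relative entropy is convex, and it does not decrease when the time interval is extended. We may therefore bound the loss conditionally on $(U,\tau)$, with the last period run to its end. Given $(U,\tau)$, the periods are independent and each starts and ends at $\zero$, so their relative entropies add. The initial wait contributes at most $nL$.

\paragraph{One period.} Consider the period starting at $t$. Let $\hat\pi$ be the law of its plan profile, let $\pi=\pi_{W^t}$, and let $N=\sum_vN_v$. The trajectory determines $\bx$. With respect to Lebesgue measure on the switching times, it has density $\hat\pi(\bx)\delta^{-N}B^n$. Each agent makes equally many switches in the two directions, so the default density of the same trajectory is
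\[
\prod_v\Gamma_v^{N_v+1}\cdot\exp\Big(-\int_t^{t+L}\sum_va_v(X_{v,s})\,\d s\Big).
\]
Take the logarithm of the ratio, substitute \eqref{eq:pi}, and bound the bonus by $n$. The loss in the period is then at most
\begin{align}\label{eq:period}
D(\hat\pi\|\pi)+K\delta\Lambda(W^t)+nA
+\E\Big[\int_t^{t+L}W_{f_s}(X_s)\,\d s-\delta\sum_{k=1}^KW^t(x^k)\Big].
\end{align}

We have $\|\hat\pi-\pi\|_{\rm TV}\le\zeta$, and \eqref{eq:pi} gives $\ln(1/\min\pi)\le CnK\ln(KB/\theta)$. Hence $D(\hat\pi\|\pi)\le Cn$, by Lemma~\ref{lm:KL} in Appendix~\ref{app:misc}. The bracket in \eqref{eq:period} is at most $Cn\ell$ in absolute value. At a further cost of $Cn$, we may therefore compute its expectation with $\bx\sim\pi$.

Call the slots $k=1,\ldots,K$ the \emph{working} slots. The rest of the period has length at most $2/B$ and contributes at most $Cn$. Replacing $X_s$ by $x^k$ throughout each working slot $k$ changes the integral by at most $B\delta N=N/m$. By Lemma~\ref{lm:hazard}, the mean of this error is at most $C$. Finally,
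\[
W_{f_s}-W^t=\beta(f_s-F_t)+U|\cdot|,
\]
and the last term contributes at most $n$. So the loss in the period is at most
\begin{align}\label{eq:period2}
CnA+\sum_{k=1}^K\int_{t+k\delta}^{t+(k+1)\delta}
\Big[\Lambda(W^t)+\ave{\pi^k_{W^t},\beta(f_s-F_t)}\Big]\d s .
\end{align}

\paragraph{Summing over periods.} The integrand in \eqref{eq:period2} is at most $CnBA$ in absolute value. Times outside $[L,T]$ therefore contribute at most $CnA\ell$ in total.

Let $s\in[L,T]$ lie in working slot $k$ of the period starting at $t$. The difference $F_s-F_t$ is $(s-t)/s$ times a difference of two admissible costs. Thus $W^t-W^s=\beta(F_t-F_s)$ has Lipschitz constant at most $\eta_s=BL/s$ and sup norm at most $n\eta_s$. By Lemma~\ref{lm:stable}, the integrand is at most
\begin{align}\label{eq:integrand}
\Lambda(W^s)+\ave{\pi^k_{W^s},\beta(f_s-F_s)}+2n\eta_s+2B\,\Theta_k(W^s,\eta_s).
\end{align}
The same lemma gives $\E_U\Theta_k(W^s,\eta_s)\le2n\eta_s\ell/B$. So the last two terms of \eqref{eq:integrand} have mean at most $Cn\ell^2/s$.

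The expression \eqref{eq:integrand} depends on $\tau$ only through $k$. For a fixed $s\ge L$, each value $k\in\{1,\ldots,K\}$ has probability $\delta/L$. Averaging the first two terms over $\tau$ therefore gives $K\delta/L$ times
\begin{align*}
\Lambda(W^s)+\ave{\nu_{W^s},\beta(f_s-F_s)}=\frac{\d}{\d s}\big[s\Lambda(W^s)\big].
\end{align*}
This identity holds for almost every $s$, because $s\,\frac{\d}{\d s}F_s=f_s-F_s$. Since $1-2/\ell\le K\delta/L\le1$, dropping the factor $K\delta/L$ costs at most $CnBAT/\ell$ over $[L,T]$.

There are at most $BT/\ell+1$ periods, and $L|\Lambda(W^L)|\le CnA\ell$. Integrating over $[L,T]$, we conclude that
\[
\mathcal L_T(\sP)\le T\,\E_U\Lambda(W^T)+CnA\Big(\frac{BT}\ell+\ell\Big)+Cn\ell^2\ln(BT).
\]
Since $U\ge0$, Proposition~\ref{prop:value} gives $\Lambda(W^T)\le\lambda(W_{F_T})+CnBA/\ell$. The regret bound follows on substituting $\ell=\lceil(BT)^{1/3}\rceil$. The number of revisions follows from Theorem~\ref{thm:mix} and the choice of $\zeta$. \qed

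\section{Conclusion}

For binary coordination networks in continuous time, the high-temperature barrier can be removed by planning. The same logit rule that stalls on actions mixes rapidly on plans, provided every plan runs from one extreme action to the other. This gives polynomial-time algorithms for the optimal value of submodular Kullback--Leibler control and for the ground energy of quantum Ising ferromagnets in arbitrary fields. It also gives a no-regret strategy at every temperature.

Some questions remain. Our results do not give a polynomial-time algorithm for \#BIS. The translation in Lemma~\ref{lm:slide} is cheap only because each slot carries a small weight, and a classical Gibbs measure has no such direction of translation. Our agents follow sampled plans, and we do not compute the optimal feedback rates at a prescribed profile. Finally, we do not know whether $T^{2/3}$ can be improved to $\sqrt T$ with regret per agent that is still independent of $n$.

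\appendix

\section{Proof of Lemma~\ref{lm:eig}}\label{app:eig}

Let $\chi$ be the positive ground state of $H_{W_f}$, which exists by the Perron--Frobenius theorem. Let $\mu_0$ be the reversible product measure of the default dynamics. Put $\varphi=\chi/\sqrt{\mu_0}$ and $c_v(x)=\ln\varphi(x\oplus e_v)-\ln\varphi(x)$. Detailed balance gives
\[
a_v(x_v)e^{c_v(x)}=\Gamma_v\,\chi(x\oplus e_v)/\chi(x),
\]
so $W_f(x)-\sum_va_v(x_v)e^{c_v(x)}=\lambda(W_f)$ for every $x$.

Now $b\ln(b/a)-b\ge bc-ae^c$, with equality at $b=ae^c$. Hence \eqref{eq:rate} is at least
\[
\lambda(W_f)+\sum_x\nu(x)\sum_vb_v(x)c_v(x).
\]
The last sum vanishes because $\nu$ is invariant. Equality holds for $b_v(x)=a_v(x_v)e^{c_v(x)}$. \qed

\section{An entropy estimate}\label{app:misc}

\begin{lemma}\label{lm:KL}
If $\pi$ is strictly positive on a finite set and $\|\hat\pi-\pi\|_{\rm TV}=\epsilon$, then $D(\hat\pi\|\pi)\le\epsilon\,\big(1+\ln(1/\min\pi)\big)$.
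\end{lemma}

\begin{proof}
Write $\hat\pi=(1-\epsilon)\mu+\epsilon\mu'$, where $\mu,\mu'$ are probability measures and $(1-\epsilon)\mu=\min\{\hat\pi,\pi\}$. By convexity,
\[
D(\hat\pi\|\pi)\le(1-\epsilon)\ln\frac1{1-\epsilon}+\epsilon\ln\frac1{\min\pi},
\]
and the first term is at most $\epsilon$.
\end{proof}

\end{document}
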